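\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}
\title[Exclusion processes in random environments]{The Stationary Distributions of One Dimensional Nearest Neighbor Exclusion Processes in Random Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the extremal stationary distributions of the nearest neighbor exclusion process on $\Z$ in an i.i.d.\ environment. If there are nonreversible ones, then there are exactly two for each flux strictly between zero and the maximal flux, and at most two at the maximal flux. The same is true in ergodic environments with uniformly positive drift. Below the maximal flux, it is true in every environment with uniformly positive drift.
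\end{abstract}
\maketitle

\section{Introduction}

A driven particle system can be stationary while carrying a current. For the homogeneous exclusion process, the distributions with this property are mixtures of product measures, and their explicit form is the basis of the theory. In a disordered medium no such formula is available. Our purpose is to classify these distributions without one. We consider the process on $\{0,1\}^{\Z}$ in which a particle at $i$ jumps to $i+1$ at rate $p_i\in(0,1)$ and to $i-1$ at rate $q_i=1-p_i$, provided the target is vacant. Let $\I$ be its set of stationary distributions and $\I_e$ the set of extreme points of $\I$. The flux of $\mu\in\I$,
\[
\phi(\mu)=p_i\,\mu\{\eta(i)=1,\eta(i+1)=0\}-q_{i+1}\,\mu\{\eta(i)=0,\eta(i+1)=1\},
\]
is the same for all $i$.

Liggett (1976) found $\I_e$ for constant $p_i$. Chayes and Liggett (2007), referred to below as [CL], showed for arbitrary $p_i$ that stationary distributions in $\I_e$ with zero flux are reversible. For i.i.d.\ $p_i$, they proved that a nonreversible stationary distribution exists if and only if $p_0$ is bounded away from $\frac12$ on one side. They did not determine how many there are, or which fluxes occur. For ergodic environments, Bahadoran, Guiol, Ravishankar and Saada (2014) showed that the extremal stationary distributions which are jointly shift invariant with the environment are indexed by a closed set of densities. That set is not identified, and shocks and other distributions lacking this invariance are not covered. Basu, Sarkar and Sly (2017) constructed stationary distributions for the totally asymmetric process with one slow bond.

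Except in Proposition 1 and Theorem 3(a), we assume that for some $\epsilon>0$,
\begin{equation}\label{drift}
p_i\ge\tfrac12+\epsilon\quad\text{for all }i.
\end{equation}
By Proposition 1, Theorem 1 and Corollary 2 of [CL], all fluxes are then nonnegative, and $J=\max_{\I}\phi$ is positive. Moreover, the members of $\I_e$ with zero flux are the pointmasses $\delta_0,\delta_1$ on the constant configurations and the reversible blocking measures $\nu_n$, $n\in\Z$. The latter concentrate on configurations that are empty far to the left and full far to the right.

Let $N_t$ be the net number of particles that cross from $0$ to $1$ by time $t$. Our first result is the estimate that replaces explicit formulas. It is proved in Section 3.

\begin{proposition}
Take any $p_i\in(0,1)$ and $n\geq1$. Consider the stationary process on $[-n,n]$ in which particles enter at $-n$ at rate $\alpha>0$ and leave from $n$ at rate $\beta>0$. If its flux is $\phi$, then $\Var N_t\le(\phi+2q_1)t$.
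\end{proposition}

The next result requires no regularity of the environment. Inequalities between measures refer to the stochastic order.

\begin{theorem}
Assume \eqref{drift}. There are $\mu_j^-,\mu_j^+\in\I_e$ with flux $j$, for $0<j\le J$, with the following properties.
\begin{itemize}
\item[(a)] For $j<J$, they are distinct, and are the only members of $\I_e$ with flux $j$.
\item[(b)] The members of $\I_e$ with flux $J$ are totally ordered. The least is $\mu_J^-$ and the greatest is $\mu_J^+$.
\item[(c)] $\mu_j^-$ is increasing and $\mu_j^+$ is decreasing in $j$. Both are weakly continuous in $j$, with limits $\delta_0$ and $\delta_1$ respectively as $j\downarrow0$.
\item[(d)] $\Var N_t\le 2t$ under each $\mu_j^\pm$.
\end{itemize}
\end{theorem}

This is proved in Section 5, after shocks have been dealt with in Section 4. In Section 6 we complete the picture for random environments.

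\begin{theorem}
Suppose $\{p_i\}$ is stationary and ergodic and satisfies \eqref{drift}. With probability one, $\mu_J^-$ and $\mu_J^+$ are the only members of $\I_e$ with flux $J$.
\end{theorem}

Together these give the following extension of Theorem 3 of [CL]. The case in which $p_0$ is bounded above by a number less than $\frac12$ follows by reflection.

\begin{theorem}
Suppose the $p_i$ are i.i.d., and let $p_*$ and $p^*$ be the essential infimum and supremum of $p_0$. The following hold with probability one.
\begin{itemize}
\item[(a)] {\rm([CL])} If $p_*\le\frac12\le p^*$, every stationary distribution is reversible.
\item[(b)] If $p_*>\frac12$, then $J=(2p_*-1)/4$ and
\[
\I_e=\{\delta_0,\delta_1\}\cup\{\nu_n:n\in\Z\}\cup\{\mu_j^-,\mu_j^+:0<j\le J\}.
\]
\end{itemize}
\end{theorem}

\noindent{\bf Remarks.} For constant $p_i$, the $\mu_j^\pm$ are the two homogeneous product measures with flux $j$, and we recover Liggett's list. In that case $\mu_J^-=\mu_J^+$. We do not address when this equality holds in general. It corresponds to the absence of a plateau in the flux function; for the totally asymmetric process with site disorder, plateaus were found by Bahadoran and Bodineau (2018) and Sly (2016). We also have not been able to prove the conclusion of Theorem 2 for every environment satisfying \eqref{drift}.

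Results related to the existence part of Theorem 1 have recently appeared in last passage percolation. Janjigian, Rassoul-Agha and Sepp\"al\"ainen (2026), adapting OpenAI (2026), prove differentiability of the shape function, and diffusive bounds on stationary increments occur in the preprint arXiv:2612.38671. We do not use these results, since our process has no exact last passage representation. Borrowed ideas are credited where they are used.

\section{Comparison of stationary processes}

In this section, we set up the coupling used throughout. Put $\lambda=(1-2\epsilon)/(1+2\epsilon)$. The constants $C$, $c>0$ and $\theta\in(0,1)$ depend only on $\epsilon$.

Bond $i$ joins the sites $i$ and $i+1$. It carries independent Poisson processes of \emph{forward rings}, at rate $p_i$, and \emph{backward rings}, at rate $q_{i+1}$, for $t\in\mathbb R$. A \emph{height function} for $\eta$ is an integer function on bonds with $h(i-1)-h(i)=\eta(i)$. Forward and backward rings at $i$ replace $h(i)$ by
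\[
\min\{h(i-1),h(i+1)+1\}\quad\text{and}\quad\max\{h(i-1)-1,h(i+1)\}
\]
respectively. Write $S_{s,t}$ for the resulting map from time $s$ to time $t$. This is the basic coupling, and $N_t=h_t(0)-h_0(0)$.

Each ring commutes with the addition of constants, and preserves both the order of height functions and the order of configurations. Adding forward rings or deleting backward rings can only raise heights. If $\xi\le\xi'$ have heights $f,g$, then $f-g$ is nondecreasing, and increases exactly at the \emph{discrepancies}, the sites where $\xi<\xi'$. We will use only the bounds $\frac12+\epsilon\le p_i\le1$ and $q_i\le\frac12-\epsilon$. These are preserved on reflecting space and exchanging particles with holes, an operation to which we refer as \emph{symmetry}.

Given bonds $y<z$, there is positive probability that in a unit of time $y$ and $z$ do not ring, while the rings between them push all particles to the right. Every height function then satisfies
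\begin{equation}\label{sort}
h(i)=\min\{h(y),h(z)+z-i\},\qquad y\le i\le z.
\end{equation}
We call this \emph{sorting} $[y,z]$.

By a \emph{state} we mean a process $\eta_t$, $t\in\mathbb R$, that evolves according to the rings and is a fixed measurable function of the rings before $t$, viewed from time $t$. Any family of states is jointly stationary and ergodic. Monotone limits of states are states. We say that a relation holds \emph{near} $-\infty$ if it holds at all sites to the left of some random site, and similarly for $+\infty$.

\begin{lemma}
Each $\mu\in\I_e$ is the distribution of a unique state, and the distribution of any state is in $\I_e$. Two states are either ordered, or else have different fluxes and cross once. In the latter case, the one with larger flux is the larger near $-\infty$ and the smaller near $+\infty$.
\end{lemma}

\begin{proof}
The following is shown in the proof of Theorem 1 of [CL], by the method of Liggett (1976). Under an extremal stationary distribution of the coupled process, the two configurations are either ordered, or their difference has exactly one sign change, with infinitely many nonzero terms on each side of it.

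In the second case, let $h$ be the height of the configuration that is larger on the left, and $h'$ that of the other. Then $h_t-h_t'$ has a minimum $m_t$, which is nondecreasing in $t$. It increases with positive probability, as one sees by sorting an interval that has all minimizers in its interior. Since $h_t(0)-h'_t(0)-m_t$ is stationary, the ergodic theorem shows that $h$ has the strictly larger flux.

Now take two stationary processes with distribution $\mu\in\I_e$ that are conditionally independent given the rings. They form a stationary coupled process. Its extremal components have both marginals equal to $\mu$, so they are ordered, and hence concentrate on the diagonal. Thus $\eta_t$ is a function of the past rings. The remaining statements follow, since states are jointly ergodic.
\end{proof}

The height of a state satisfies $h_t(x)/t\to\phi(\eta)$ as $t\to\pm\infty$. If two states agree near $-\infty$, or near $+\infty$, their heights can be normalized so that the difference is stationary. Their fluxes are then equal.

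The next lemma says that the evolution almost commutes with taking minima. The comparison with a blocking measure comes from Bal\'azs and Sepp\"al\"ainen (2009). For its use with minima of height functions, see Aggarwal, Corwin and Hegde (2024). Given evolving configurations $\xi\le\xi'$ with heights $f,g$, let $\OO$ be the $\sigma$-field generated by their paths and by the times, but not the directions, of the rings at each bond.

\begin{lemma}
(a) If $m=S_{s,t}(f_s\wedge g_s)$, then $m\le f_t\wedge g_t$, and
\[
P\big(m(x)<(f_t\wedge g_t)(x),\ m(x)\le(f_t\vee g_t)(x)-n\mid\OO\big)\le C\theta^n.
\]
(b) If $\xi\le\xi'$ are states, there is a process $G_t(x)\ge0$, stationary in $t$, such that
\begin{equation}\label{min}
S_{s,t}\big[(f_s+a)\wedge(g_s+b)\big]\ge(f_t+a)\wedge(g_t+b)-G_t
\end{equation}
for all $s\le t$ and $a,b\in\Z$. It depends on $x$ only through $f_t(x)-g_t(x)$, and
\[
P(G_t(x)\ge n\mid\OO)\le C\theta^n,\qquad P(G_t(x)=0\mid\OO)\ge c.
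\]
\end{lemma}

\begin{proof}
The configuration of $m$ lies between $\xi$ and $\xi'$. So $m=g+u(f-g)$, where $u$ has increments $0$ or $1$, and initially $u(k)=k\wedge0$. The function $u$ changes only at rings of a bond both of whose sites are discrepancies. If $f-g=k$ at that bond, a forward ring gives $u(k)$ the largest value compatible with $u(k\pm1)$, and a backward ring gives it the smallest.

The directions of these rings do not affect $f$ or $g$. Given $\OO$, they are therefore independent, and each is forward with probability at least $1/(1+\lambda)$. Consider the same updates with this probability exactly. Each preserves the distribution on $\{u:u(k)\le k\wedge0\text{ for all }k\}$ proportional to $\lambda^{|u|}$, where $|u|=\sum_k(k\wedge0-u(k))$. This is a distribution on integer partitions, so $|u|$ has an exponential tail. By monotonicity, our $u$ dominates a sample from it. Finally, $u(k)=k\wedge0-d$ with $d\ge1$ implies $|u|\ge d+|k|$. When $k=(f_t-g_t)(x)$, we have $d+|k|=(f_t\vee g_t-m)(x)$. This proves (a).

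For (b), let $d_a$ be the supremum over $s\le t$ of
\[
f_t(x)\wedge(g_t(x)+a)-S_{s,t}[f_s\wedge(g_s+a)](x),
\]
and put $G_t(x)=\sup_ad_a$. The displayed quantity increases as $s\downarrow-\infty$, so (a) gives $P(d_a\ge n\mid\OO)\le C\theta^{n+|f_t(x)-g_t(x)-a|}$ for $n\geq1$. Summing on $a$ gives the tail bound. Also $P(d_a=0\mid\OO)$ is at least the probability of the empty partition. The events $\{d_a=0\}$ are increasing in the conditionally independent directions, so Harris' inequality gives the last assertion.
\end{proof}

\section{Existence of extremal stationary distributions with a given flux}

In this section, we prove Proposition 1 and construct the $\mu_j^\pm$. The inequality \eqref{pos} below rests on the preservation of monotone densities, as in Peres and Winkler (2013). Using an antisymmetric cancellation between two copies driven by the same noise is in the spirit of Gu and Quastel (2024).

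\begin{proof}[Proof of Proposition 1]
Heights are now defined on the bonds $-n-1,\dots,n$. The two end bonds have only forward rings, at rates $\alpha$ and $\beta$. Let $c_i^\pm$ be the forward and backward rates at bond $i$, let $e_i$ be the indicator of that bond, and let $\mu(h)$ be the stationary probability of the configuration of $h$. We first show that if $h$ and $h+e_i$ are both height functions, then
\begin{equation}\label{pos}
c_i^+\mu(h)\ge c_i^-\mu(h+e_i).
\end{equation}
By continuity, we may give the end bonds small positive backward rates. The height process is then reversible with respect to $\pi(h)=\prod_i(c_i^+/c_i^-)^{h(i)}$, and $\pi\{h(0)\le0\}<\infty$. Start it from $\pi$ restricted to this set. The density with respect to $\pi$ at time $t$ is $P^h(h_t(0)\le0)$, which is decreasing in $h$. So the measure at time $t$ satisfies \eqref{pos}. Sum over additive constants and let $t\to\infty$.

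Let $a,b$ range over the possible rings, regarded as maps on height functions, with rates $c_a,c_b$. Suppose $\psi(h,h')$ is antisymmetric, and is unchanged when a constant is added to both arguments. Put
\[
\psi_s(h,h')=E\psi(S_{-s,0}h,S_{-s,0}h'),\qquad\Gamma(s)=\sum_ac_a\int\psi_s(h,ah)\,d\mu.
\]
The backward equation, and then the stationarity of $\mu$, give
\begin{align*}
\Gamma'(s)&=\sum_{a,b}c_ac_b\int[\psi_s(bh,bah)-\psi_s(h,ah)]\,d\mu\\
&=\sum_{a,b}c_ac_b\int[\psi_s(bh,bah)-\psi_s(bh,abh)]\,d\mu.
\end{align*}
Only terms with $abh\ne bah$ contribute. Suppose $a$ and $b$ have opposite directions. Then they are at the same or adjacent bonds, and $(bah,abh)$ is $(bh,ah)$ in the first case and $(ah,bh)$ in the second. In both cases the terms $(a,b)$ and $(b,a)$ cancel by antisymmetry.

Suppose they have the same direction. Then they are at adjacent bonds, and one of them, say $a$, changes $h$, while $bh=h$ and $bah\ne ah$. The two terms add up to $\psi_s(h,bah)-\psi_s(h,ah)-\psi_s(ah,bah)$. Combining each such forward triple with its reversal, we obtain
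\begin{equation}\label{tri}
\Gamma'(s)=\sum w\,[\psi_s(h^0,h^2)-\psi_s(h^0,h^1)-\psi_s(h^1,h^2)].
\end{equation}
The sum is over triples $h^0$, $h^1=h^0+e_i$, $h^2=h^1+e_k$ with $|i-k|=1$, modulo constants, in which the second step is not possible before the first. The weight is $w=c_i^+c_k^+\mu(h^0)-c_i^-c_k^-\mu(h^2)$, which is nonnegative by \eqref{pos}.

Fix $T$, and let $F(h)=h(0)$, $H(h)=(S_{0,T}h)(0)$ and $U=H-F$. Write $\Delta F=F(h')-F(h)$, and similarly for $\Delta H$. We use two choices of $\psi$:
\[
\psi(h,h')=\tfrac12E[(U(h)+U(h'))\Delta F],\qquad\psi^*(h,h')=E\min(\Delta F,\Delta H)\quad(h\le h').
\]
The second is extended antisymmetrically, and is zero on incomparable pairs.

Evolve a triple from time $-s$ to time $0$. Let $(x_1,x_2)$ and $(y_1,y_2)$ be the increments of $(F,H)$ from its first member to its second, and from its second to its third. These vectors and their sum lie in $\{0,1\}^2$, because $h^0\le h^1\le h^2\le h^0+1$. The bracket in \eqref{tri} equals $\pm\frac12E(x_1y_2-x_2y_1)$ for $\psi$, being the expected signed area of a triangle. For $\psi^*$ it equals $E|x_1y_2-x_2y_1|$. Hence
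\begin{equation}\label{dom}
2\,[\Gamma(0)-\Gamma(\infty)]\le\Gamma^*(\infty)-\Gamma^*(0).
\end{equation}

To evaluate the limits, fix the rings. Then $F(S_{-s,0}h)-h(0)$ is a function of the configuration of $h$, so stationarity gives
\[
\sum_ac_a\int[F(S_{-s,0}ah)-F(S_{-s,0}h)]\,d\mu=\phi.
\]
With probability tending to one, $S_{-s,0}$ maps all configurations to the same one. On this event $U(S_{-s,0}h)$ does not depend on $h$, and $\Delta H=\Delta F$. Always $|\Delta F|\le1$, and $|U|$ is at most the number of rings at bond $0$ in $[0,T]$. Therefore $\Gamma(\infty)=\phi^2T$ and $\Gamma^*(\infty)=\phi$.

Finally, conditioning on an initial short time interval gives, with $h'=ah$,
\[
\frac d{dT}EN_T^2=\sum_ac_a\int E[(\Delta F)^2+2\Delta F\,U(ah)]\,d\mu
=2\Gamma(0)+\sum_ac_a\int E[\Delta F\Delta H]\,d\mu.
\]
Here $E[\Delta F\Delta H]$ equals $\psi^*(h,ah)$ for forward $a$ and $-\psi^*(h,ah)$ for backward $a$, and it vanishes unless $a$ is at bond $0$. So the last sum is at most $\Gamma^*(0)+2q_1$. By \eqref{dom}, $\frac d{dT}\Var N_T\le\phi+2q_1$.
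\end{proof}

Now assume \eqref{drift}, and let $\phi_n(\alpha,\beta)$ be the flux in Proposition 1. It is continuous and at most $\alpha\wedge\beta$. Comparison of heights with the infinite system gives $\phi_n(1,1)\ge J$. For rational $j\in(0,J)$, let $\alpha_n(j)$ and $\beta_n(j)$ be the least solutions of $\phi_n(\alpha,1)=j$ and $\phi_n(1,\beta)=j$. These increase with $j$.

Couple the stationary processes with boundary rates $(\alpha_n(j),1)$, $(1,1)$ and $(1,\beta_n(j))$ monotonically, for all such $j$, and take a subsequential limit as $n\to\infty$. The limit is stationary for the basic coupling on $\Z$. Its marginals with index $j$ satisfy
\begin{equation}\label{var}
E(N_t-jt)^2\le2t
\end{equation}
by Proposition 1. By the ergodic theorem, almost all of their extremal components have flux exactly $j$. Those of the middle marginal have flux $J$, since $J$ is maximal. Choosing an extremal component of the coupling, we get a state $\eta^*$ with flux $J$, and states with flux $j$ such that
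\begin{equation}\label{chain}
\eta_j^-\le\eta_{j'}^-\le\eta^*\le\eta_{j'}^+\le\eta_j^+,\qquad j<j'.
\end{equation}
For irrational $j$ and for $j=J$, define $\eta_j^\pm$ as monotone limits along rationals increasing to $j$. Let $\mu_j^\pm$ be their distributions.

\section{Nonexistence of stationary shocks}

In this section, we give a condition under which a shock cannot carry a current. As in Bramson, Liggett and Mountford (2002), the obstruction is that the currents on its two sides fluctuate. The last step of the proof follows the idea of Aizenman, Goldstein and Lebowitz (2001) that bounded fluctuations force periodicity.

Let $\xi\le\eta\le\xi'$ be states with heights $f,h,g$. Call $\eta$ a \emph{shock between $\xi$ and $\xi'$} if $\eta=\xi$ near $-\infty$ and $\eta=\xi'$ near $+\infty$. The three fluxes are then equal. Normalize the heights so that $f=h$ near $-\infty$ and $g=h$ near $+\infty$. Then $D_t=f_t-g_t$ is a function of the three configurations at time $t$, so it is stationary. Put
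\[
W_r(x)=S_{-r,0}(f_{-r}\vee g_{-r})(x)-f_0(x).
\]
This is nondecreasing in $r$, nonincreasing in $x$, and at least $-D_0(x)$.

\begin{proposition}
Suppose there is a shock between $\xi$ and $\xi'$, and that they have infinitely many discrepancies in each direction. If $W_r(0)/\log r\to\infty$ a.s., then $\phi(\xi)=0$.
\end{proposition}

\begin{proof}
Let $Q_t$ be the first bond at which $D_t=1$. Then the site $Q_t$ is a discrepancy. For $t>0$, take two independent systems of rings, $L$ and $R$. Use those of $L$ at bonds $i<Q_{t-}$ and those of $R$ at bonds $i\ge Q_{t-}$. Since the choice is predictable, the rings used again form a Poisson system with the correct rates, independent of the past. We let these define $S_{s,t}$ and drive $\xi,\eta,\xi'$. Put
\[
f^L_t=S^L_{0,t}f_0,\qquad g^R_t=S^R_{0,t}g_0.
\]

\emph{Step 1: $(f^L_t(0)-f_t(0))^+$ and $(g^R_t(0)-g_t(0))^+$ are tight.} By symmetry, we need only consider the first. Let $\zeta_t\le\xi_t$ start from the particles of $\xi_0$ to the left of $Q_0$. It moves with the rings, except that a particle is removed as soon as it jumps across the discrepancy $Q$. The removal times $\tau_1<\tau_2<\cdots$ have intensity at most one. Regard the initial deletion as a removal at $\tau_0=0$.

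Let $v_t$ be the height of $\zeta_t$, with $v_0=f_0$ near $-\infty$, and with each removal raising $v$ to the right of the removed particle. Then $v\ge f$. Since $\zeta$ is empty from $Q$ on, it also evolves according to $L$ between removals, so $v\ge f^L$.

Fix $x$ and $t$. For $\tau_k\le t$, put
\[
Y_k=(S_{\tau_k,t}v_{\tau_k})(x),\qquad V_k=S_{\tau_k,t}(f_{\tau_k}\vee g_{\tau_k})(x),\qquad Y_{-1}=f_t(x).
\]
The last $Y_k$ is $v_t(x)$. Let $\tilde v$ be the height at time $\tau_k$ after the jump but before the removal, so that $Y_{k-1}=(S_{\tau_k,t}\tilde v)(x)$. To the left of $Q$ we have $\tilde v=v$, and from $Q$ on we have $\tilde v\ge f=f\vee g$. So $\tilde v\ge v\wedge(f\vee g)$ at time $\tau_k$. Also, the configuration of $f\vee g$ dominates $\zeta$.

We may therefore apply Lemma 2(a) at the stopping time $\tau_k$, with $n_k=K+C_0\log(2+t-\tau_k)$. Given the past,
\[
P(Y_{k-1}<Y_k,\ Y_{k-1}\le V_k-n_k)\le C\theta^{n_k}.
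\]
Choose $C_0=2/\log(1/\theta)$. The probability that one of these events occurs is then at most $C\theta^K$, uniformly in $x$ and $t$. If none occurs, and $V_k-f_t(x)\ge n_k$ for all $k$, induction gives $Y_k=f_t(x)$ for all $k$. By stationarity,
\[
P(f_t^L(x)>f_t(x))\le C\theta^K+P\big(W_r(x)<K+C_0\log(2+r)\text{ for some }r\ge0\big).
\]
For $x\le0$, $W_r(x)\ge\max\{W_r(0),-D_0(x)\}$. So the last term tends to zero as $x\to-\infty$. Since heights are Lipschitz, Step 1 follows.

\emph{Step 2: the current is tight after centering.} Condition on the past at time $0$. Then $f_t^L(0)$ and $g_t^R(0)$ are independent, and have the same distributions as $f_t(0)$ and $g_t(0)$. Let $\Psi$ be the conditional distribution function of $f_t(0)$. Let $e$ be the conditional probability that at least one of
\[
|D_t(0)|\le K,\qquad f^L_t(0)\le f_t(0)+K,\qquad g^R_t(0)\le g_t(0)+K
\]
fails. Then for every $m$,
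\[
\Psi(m)\le e+P\big(f^L_t(0)\le m+K,\ g^R_t(0)\le m+2K\big)\le2e+\Psi(m+3K)^2.
\]
Given $\gamma\in(0,\frac12)$, choose $K$ so that $P(e>\gamma/8)\le\gamma$ for all $t$. If $e\le\gamma/8$ and $\gamma\le\Psi(m+3K)\le1-\gamma$, then $\Psi(m+3K)-\Psi(m)\ge\gamma/4$. So an interval of length $3K(4/\gamma+2)$ has conditional probability at least $1-2\gamma$.

It follows that $N_t-N'_t$ is tight, where these are the currents of two copies of $\xi$ that have the same rings before time $0$ and independent rings afterwards. The increments of this difference over $[s,s+t]$ are therefore tight, uniformly in $s$ and $t$. Each copy is a function of its own rings, so the two increments become independent as $s\to\infty$. Hence $N_t-m_t$ is tight, where $m_t$ is a median of $N_t$. By stationarity, $m_{s+t}-m_s-m_t$ is bounded. With the ergodic theorem, this gives $m_t=\phi(\xi)t+O(1)$.

\emph{Step 3.} Suppose $\phi(\xi)>0$. Let $t_0=1/(2\phi(\xi))$, and let $\sigma$ shift the rings by time $t_0$. By Schmidt (1977, Theorem 11.8), a real function whose ergodic sums are tight is a measurable coboundary. So $N_{t_0}-\frac12=u\circ\sigma-u$ for some $u$. Since $N_{t_0}$ is an integer, $e^{2\pi iu}\circ\sigma=-e^{2\pi iu}$. This is impossible, because $\sigma^2$ is ergodic.
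\end{proof}

\section{Stationary distributions with less than maximal flux}

In this section, we prove Theorem 1. The main point is that discrepancies with no net flux cannot persist among discrepancies of lower priority that have positive flux.

\begin{lemma}
Let $\xi\le\xi'$ and $\xi\le\eta$ be states, with $\phi(\eta)\le\phi(\xi)$ and $\phi(\eta)<\phi(\xi')$.
\begin{itemize}
\item[(a)] If $\eta\le\xi'$ near $-\infty$, then $\eta=\xi$ near $-\infty$.
\item[(b)] If $\eta\le\xi'$ everywhere, then $\eta=\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f,h,g$ be the heights of $\xi,\eta,\xi'$, and put $A=h-f$ and $B=g-h$. Then $A$ is nonincreasing in $x$. Since $\eta$ and $\xi'$ have different fluxes, $B_t(x)\to\infty$ as $x\to-\infty$. Also $B_t(0)/t$ has a positive limit as $t\to\pm\infty$. So $M_t=\sup_{u\le t}B_u(0)$ is finite and tends to $\infty$, and $M_t-B_t(0)$ is stationary. Let $G$ be as in Lemma 2 for $\xi\le\xi'$. Choose $n$ and then $x<0$ so that the stationary events
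\[
E_t=\{G_t(x)\le n<B_t(x)-M_t\}
\]
have positive probability.

Fix $y<0$, and let $a=A_0(y)$. For large $t$, we have $h\ge(f+a)\wedge(g-M_t)$ on $(-\infty,0]$ at time $0$, and at bond $0$ throughout $[0,t]$. The evolution of $(f_0+a)\wedge(g_0-M_t)$ stays below $(f+a)\wedge(g-M_t)$. By monotonicity of the rings at negative bonds, it therefore stays below $h$ on $(-\infty,0]$ up to time $t$. By \eqref{min},
\[
h_t(x)\ge(f_t(x)+a)\wedge(g_t(x)-M_t)-G_t(x).
\]
On $E_t$, this forces $A_t(x)\ge a-n$.

If (a) fails, $a$ can be taken arbitrarily large. Then $A_t(x)\to\infty$ along the integer times at which $E_t$ occurs. Kesten (1975) proved that sums of a stationary sequence which tend to $\infty$ grow at least linearly. Applied to the increments between these times, this contradicts $\lim A_t(x)/t=\phi(\eta)-\phi(\xi)\le0$.

For (b), we now know that $a=A_t(-\infty)$ is finite. It does not depend on $t$, and $a-A_t(x)\geq0$ is stationary. Since $B_0$ is nonincreasing, $h_0\ge(f_0+a)\wedge(g_0-b)$ for some $b$ determined at time $0$. For each $x$, $g_t(x)-f_t(x)\to\infty$ in probability. Lemma 2(a) then gives $P(A_t(x)<a)\to0$. So $A\equiv a$.
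\end{proof}

\begin{proof}[Proof of Theorem 1]
(a) Let $\eta$ be a state with flux $j\in(0,J)$. By Lemma 1, it is comparable with both $\eta_j^-$ and $\eta_j^+$. These are distinct by \eqref{chain}. If $\eta\le\eta^*$, apply Lemma 3(b) to $\eta$ and $\eta_j^-$, in the appropriate order, with $\xi'=\eta^*$. This gives $\eta=\eta_j^-$. By symmetry, $\eta\ge\eta^*$ implies $\eta=\eta_j^+$.

Otherwise, $\eta$ crosses $\eta^*$, and is the smaller near $-\infty$. Then $\eta_j^-\le\eta\le\eta_j^+$. Lemma 3(a) and its symmetric version show that $\eta$ is a shock between $\eta_j^-$ and $\eta_j^+$. Let $f,h^*,g$ be the heights of $\eta_j^-,\eta^*,\eta_j^+$. Since $f-h^*$ is nondecreasing and $g-h^*$ is nonincreasing,
\[
f\vee g\ge h^*-h^*(0)+(f\wedge g)(0).
\]
Using this at time $-r$ gives $W_r(0)\ge(J-j)r+o(r)$. There are infinitely many discrepancies in each direction, since $\eta^*$ has a different flux. This contradicts Proposition 2.

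(b) The total order comes from Lemma 1. By symmetry, it suffices to show that a state $\xi\le\eta^*$ with flux $J$ satisfies $\xi\ge\eta_j^-$ for all $j<J$. If not, Lemma 1 gives $\xi\le\eta_j^-$ near $+\infty$. Both $\xi$ and $\eta_j^-$ are below $\eta_j^+$. The symmetric version of Lemma 3(a) then gives $\eta_j^-=\eta_j^+$ near $+\infty$. So both equal $\eta^*$ there, which is impossible since $j<J$.

(c) Monotonicity is \eqref{chain}. Continuity at $J$ holds by definition. A one-sided limit of $\eta^-_{j'}$ at $j\in(0,J)$ is a state with flux $j$ below $\eta^*$, so it is $\eta_j^-$. The limit at $0$ has zero flux. It cannot be full near $+\infty$, since $\eta^*$ is not. So its distribution is $\delta_0$. The argument for $\eta_j^+$ is symmetric.

(d) For rational $j<J$, consider the limit in Section 3 with boundary rates $(\alpha_n(j),1)$. Almost every extremal component of it has flux $j$ and lies below a state with flux $J$. By (a) and (b), this limit is $\mu_j^-$. So \eqref{var} applies to $\mu_j^-$, and likewise to $\mu_j^+$. It extends to all $j\le J$ by (c).
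\end{proof}

\section{The maximal flux in an ergodic environment}

In this section, we prove Theorems 2 and 3. The environment is stationary and ergodic. Probabilities refer to the rings, in a fixed typical environment, unless we say otherwise.

There is no difficulty with measurability in the environment. The set $\{(p,\mu):\mu\in\I_e\}$ is Borel. The joint distribution of finitely many states is the unique stationary coupling of their marginals, and so depends on $p$ and these marginals in a Borel way. The sets defined below by the existence of states are thus analytic, and hence universally measurable.

The event $\{\mu_J^-=\mu_J^+\}$ is shift invariant, and on it Theorem 2 follows from Theorem 1(b). So we assume that it has probability zero. By spatial stationarity, the discrepancies between $\eta_J^-$ and $\eta_J^+$ then have a density $\kappa>0$, the same in both directions. It is conserved in time, so it does not depend on the rings.

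\begin{lemma}
There is no shock between $\eta_J^-$ and $\eta_J^+$.
\end{lemma}

\begin{proof}
Suppose there is one, and use the notation of Section 4. We will verify that $W_r(0)/\log r\to\infty$, contradicting Proposition 2.

We need a quantitative form of sorting. Suppose the bonds $y<z$ do not ring, and let $\bar h(i)$ be the right side of \eqref{sort}. Then for any initial $h$,
\begin{equation}\label{fast}
E\lambda^{h_t(i)-\bar h(i)}\le3\qquad\text{for }y\le i\le z,\ t\ge C(z-y).
\end{equation}
By monotonicity, it suffices to check this for constant rates $p=\frac12+\epsilon$ and $q=1-p$. In that case, as in G\"artner (1988), $u_t(i)=E\lambda^{h_t(i)+i/2}$ satisfies
\[
\partial_tu(i)=\sqrt{pq}\,[u(i-1)+u(i+1)]-u(i),\qquad y<i<z.
\]
The maximum principle gives
\[
u_t(i)\le\lambda^{h(y)+i/2}+\lambda^{h(z)+z-i/2}+e^{-(1-2\sqrt{pq})t}\max u_0.
\]
Since $\max u_0\le\lambda^{\bar h(i)+i/2-(z-y)}$, we get \eqref{fast}.

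Fix an integer $M$. Let $\ell$ run through the perfect squares, and put $\Delta=C_1\ell$ and $r=\lceil e^{5\Delta}\rceil$. Here $C_1$ is an integer, depending only on $\epsilon$ and $\kappa$, such that \eqref{fast} applies at time $\Delta$ whenever $z-y\le3\ell/\kappa$.

Call an integer time $t$ \emph{regular} if, for all $\ell\ge\ell_0$ and $|k|\le M$, the first bonds at which $D_t=(k-1)\ell$ and $D_t=(k+1)\ell$ are within $3\ell/\kappa$ of each other. Since $D_t(x)/x\to\kappa$, we can choose $\ell_0$ so that this has probability greater than $\frac12$. Almost surely, for large $r$ at least $r/2$ of the times in $[-r,0]$ are regular. Note that $D$ is $\OO$-measurable: its increments are, and its additive constant is determined by the time averages of the ergodic process $D_t(0)$.

Let $w_t=S_{-r,t}(f_{-r}\vee g_{-r})$. Say that $w$ \emph{covers} $(a,b)$ at time $t$ if $w_t\ge(f_t+a)\wedge(g_t+b)$. Since $w-f$ is nonincreasing and $w-g$ is nondecreasing, it is enough for this that $w_t\ge f_t+a$ and $w_t\ge g_t+b$ at one bond. Initially $w$ covers every $(a,0)$ and every $(0,b)$.

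Go through the targets $(a,b)\in\{\ell,2\ell,\dots,M\ell\}^2$ in lexicographic order, starting at time $-r$. A \emph{trial} begins at the next regular time and lasts for time $\Delta$. Let $y$ and $z$ be the first bonds at which $D=b-a-\ell$ and $D=b-a+\ell$ when it begins. It \emph{succeeds} if neither bond rings during it, and then we pass to the next target. Given the past, a trial succeeds with probability at least $e^{-4\Delta}$. For large $\ell$, there is room for $r/(3\Delta)$ trials before time $0$. By the Borel--Cantelli lemma, all $M^2$ targets are completed by time $0$ for all large $\ell$.

Consider a successful trial, and let $i\in[y,z]$ be the bond with $w(y)=w(z)+z-i$. Except with probability $C\theta^{\sqrt\ell}+3\lambda^{\sqrt\ell}$, we have $G(y),G(z)\le\sqrt\ell$ at its beginning, and $w(i)\ge w(y)-\sqrt\ell$ at its end. The first statement follows from Lemma 2, as the times and bonds of the trials are $\OO$-measurable. The second follows from \eqref{fast}. So almost surely both hold in all $M^2$ successful trials, for all large $\ell$.

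Suppose that $(a-e,b-\ell-e)$ and $(a-\ell-e,b-e)$ were covered at some times before such a trial. By \eqref{min}, throughout the trial
\[
w(y)\ge f(y)+a-e-\sqrt\ell,\qquad w(z)\ge g(z)+b-e-\sqrt\ell.
\]
Since $f(i)\le f(y)$ and $g(i)\le g(z)+z-i$, it follows that $w$ covers $(a-e-2\sqrt\ell,b-e-2\sqrt\ell)$ at its end. By induction and one more use of \eqref{min},
\[
w_0(0)\ge(f_0\wedge g_0)(0)+M\ell-2M^2\sqrt\ell-G_0(0).
\]
As $W_r(0)$ is monotone in $r$, we conclude that $\liminf W_r(0)/\log r\ge M/(5C_1)$. Since $M$ is arbitrary, the proof is complete.
\end{proof}

It remains to exclude states between $\eta_J^-$ and $\eta_J^+$ that are not shocks. In such a state, discrepancies overtake one another at a positive rate, and we will see that the diffusive bound leaves little room for this.

Normalize all heights to vanish at bond $0$ at time $0$. If $\eta^1\le\eta^2\le\eta^3$ are states, then $h^2_0\ge h^1_0\wedge h^3_0$. So \eqref{min} shows that their currents satisfy
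\begin{equation}\label{qc}
N_t^2\ge N_t^1\wedge N_t^3-G_t(0).
\end{equation}
Take $\eta^1=\eta_J^-$ and $\eta^3=\eta_J^+$, and use Theorem 1(d) and $EN_t^2=Jt$. We find that every state with flux $J$ satisfies
\begin{equation}\label{L1}
E|N_t-Jt|\le C\sqrt t,\qquad t\ge1.
\end{equation}

By a \emph{triple} we mean three distinct states $\xi\le\eta\le\xi'$ with flux $J$. Let $f,h,g$ be their heights, and put $A=h-f$, $B=h-g$ and $\Sigma=(A,B)$. In the space variable, $A$ is nonincreasing and $B$ is nondecreasing. Let $E(x,t)$ be the event that
\[
\xi_t(x)<\xi'_t(x),\qquad G_t(x)=0,\qquad h_{t+1}\ge(f_{t+1}+A_t(x)+1)\wedge(g_{t+1}+B_t(x)+1).
\]
Its probability does not depend on $t$. Call $x$ a \emph{$\delta$-good site} if this probability is at least $\delta>0$.

The points $\Sigma_t(x)$, for the $(x,t)\in\Z^2$ at which $E(x,t)$ occurs, are all different. Indeed, at equal times the values of $B-A=f-g$ differ. At different times, \eqref{min} shows that the later point exceeds the earlier in at least one coordinate. So if $X$ is a finite set of $\delta$-good sites and $\mathcal R\subset\Z^2$, then
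\begin{equation}\label{count}
\max_{x\in X}\frac1T\sum_{t=1}^TP(\Sigma_t(x)\notin\mathcal R)\le\frac\delta2\quad\text{implies}\quad|\mathcal R|\ge\frac{\delta|X|T}2.
\end{equation}
In using this, note that each coordinate of $\Sigma_t(x)-\Sigma_t(0)$ is at most $|x|$ in absolute value.

\begin{lemma}
(a) For each $\delta$, a triple has only finitely many $\delta$-good sites.

(b) Every triple has a $\delta$-good site for some $\delta$.

(c) For each $\delta$, there is an $m$ for which there do not exist $m$ triples, each lying above the preceding one, that all have a $\delta$-good site.
\end{lemma}

\begin{proof}
(a) By \eqref{L1}, we can apply \eqref{count} for large $T$ with a square of side $C\sqrt T/\delta$. This gives $|X|\le C\delta^{-3}$.

(b) We first show that there is a good site unless $\eta$ is a shock between $\xi$ and $\xi'$. If it is not, then by symmetry we may assume that $B_0(x)\to\infty$ as $x\to\infty$. Since $\eta\ne\xi$, the probability that $A_0(y)>A_0(x)$ for some $y<x$ tends to one as $x\to\infty$. Recall that $P(G_0(x)=0)\ge c$. So there are $y<x<z$ such that, with positive probability,
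\[
G_0(x)=0,\qquad A_0(y)>A_0(x),\qquad B_0(z)>B_0(x).
\]
Replacing $x$ by the nearest discrepancy at or to the left of it changes none of these quantities, so we may also require $\xi_0(x)<\xi'_0(x)$. After sorting $[y,z]$, we have $h\ge(f+A_0(y))\wedge(g+B_0(z))$. This holds on $[y,z]$ by \eqref{sort}, and elsewhere by the monotonicity of $A$ and $B$. So $P(E(x,0))>0$.

Now suppose $\eta$ is a shock between $\xi$ and $\xi'$. For the triple $(\xi,\eta,\eta_J^+)$, $A_t(x)$ is tight, and $B_t(x)$ is of order $\sqrt t$ by \eqref{L1}. Using a rectangle of area $O(\sqrt T)$ in \eqref{count}, we see that this triple has no good site. By the previous paragraph, $\eta=\eta_J^+$ near $+\infty$. By symmetry, $\eta=\eta_J^-$ near $-\infty$. This contradicts Lemma 4.

(c) Suppose there are $m$ such triples. Let $N^1,\dots,N^{3m}$ be the currents of their members at a time $t\le T$, in increasing order of the states. Put $\gamma=\sqrt\delta/4$, and call $i$ a \emph{jump} if $|N^{i+1}-N^i|>\gamma\sqrt T$. With probability tending to one as $T\to\infty$, uniformly in $t$, all the error terms in \eqref{qc} for these states are at most $\gamma\sqrt T/2$. On this event, if $k<i$ are upward jumps, \eqref{qc} gives
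\[
N^i\ge N^{k+1}-\gamma\sqrt T/2>N^k+\gamma\sqrt T/2.
\]
Downward jumps are similar. So there are at most $8K/\gamma+2$ jumps with both values within $K\sqrt T$ of $Jt$. By \eqref{L1}, the expected number of all jumps is at most $8K/\gamma+2+Cm/K+o(1)$.

Take $K=\sqrt m$. If $m$ is large enough, depending only on $\delta$ and $\epsilon$, then for each large $T$ one of the triples contains a jump with probability at most $\delta/2$, on average over $t\le T$. For this triple, \eqref{count} gives $\delta T/2\le(2\gamma\sqrt T+O(1))^2$. This is false for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Call a state with flux $J$ \emph{intermediate} if it is neither $\eta_J^-$ nor $\eta_J^+$. Suppose that intermediate states exist with positive probability, and hence with probability one, over the environment.

No intermediate state $\eta$ can be selected as a measurable function of the environment that commutes with shifts. For then the $\delta$-good sites of $(\eta_J^-,\eta,\eta_J^+)$ would form a stationary random subset of $\Z$. It is finite by Lemma 5(a), and so it is empty. This holds for all $\delta$, contradicting Lemma 5(b).

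In particular, there are infinitely many intermediate states, since otherwise the least one would be such a selection. By Lemma 5(b) and ergodicity, there is then a nonrandom $\delta$ such that almost surely some triple of intermediate states has a $\delta$-good site. Take the supremum of the lowest members of all such triples. The states with flux $J$ are totally ordered, so this supremum is a monotone limit of a sequence, and is a state with flux $J$. It commutes with shifts of the environment and is not $\eta_J^-$. So it is $\eta_J^+$. Hence above each such triple there is another one. This contradicts Lemma 5(c).
\end{proof}

\begin{proof}[Proof of Theorem 3]
Part (a) is Theorem 3(a) of [CL]. The list in (b) follows from Theorems 1 and 2. Corollary 2 of [CL] gives $J\ge(2p_*-1)/4$.

For the reverse inequality, compare heights on an interval $[m,n]$. This shows that $J$ is at most the flux of the process on $[m,n]$ with entrance rate $p_{m-1}$ and exit rate $p_n$, and that this flux increases with the $p_i$. For each $p\in(p_*,1)$, there are arbitrarily long intervals on which $p_i\le p$. When $p_i\equiv p$, the flux tends to $(2p-1)/4$ as the interval grows, by Theorem 2.9 of Liggett (1977). Now let $p\downarrow p_*$.
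\end{proof}

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

A. Aggarwal, I. Corwin and M. Hegde, KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117 (2024).

M. Aizenman, S. Goldstein and J. L. Lebowitz, Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems, \emph{J. Stat. Phys.} 103 (2001), 601--618.

C. Bahadoran and T. Bodineau, Quantitative estimates for the flux of TASEP with dilute site disorder, \emph{Electron. J. Probab.} 23 (2018); arXiv:1602.06718.

C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, Euler hydrodynamics for attractive particle systems in random environment, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50 (2014), 403--424.

M. Bal\'azs and T. Sepp\"al\"ainen, Fluctuation bounds for the asymmetric simple exclusion process, \emph{ALEA} 6 (2009), 1--24.

R. Basu, S. Sarkar and A. Sly, Invariant measures for TASEP with a slow bond, arXiv:1704.07799 (2017).

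M. Bramson, T. M. Liggett and T. Mountford, Characterization of stationary measures for one-dimensional exclusion processes, \emph{Ann. Probab.} 30 (2002), 1539--1575.

L. Chayes and T. M. Liggett, One dimensional nearest neighbor exclusion processes in inhomogeneous and random environments, \emph{J. Stat. Phys.} 129 (2007), 193--203; arXiv:math/0701180.

J. G\"artner, Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes, \emph{Stochastic Process. Appl.} 27 (1988), 233--260.

Y. Gu and J. Quastel, Integration by parts and invariant measure for KPZ, preprint (2024).

C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433 (2026).

H. Kesten, Sums of stationary sequences cannot grow slower than linearly, \emph{Proc. Amer. Math. Soc.} 49 (1975), 205--211.

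T. M. Liggett, Coupling the simple exclusion process, \emph{Ann. Probab.} 4 (1976), 339--356.

T. M. Liggett, Ergodic theorems for the asymmetric simple exclusion process II, \emph{Ann. Probab.} 5 (1977), 795--801.

\emph{Local jumps of Busemann functions in uniform last-passage percolation}, arXiv:2612.38671 (2026).

OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026).

Y. Peres and P. Winkler, Can extra updates delay mixing?, \emph{Comm. Math. Phys.} 323 (2013), 1007--1016.

K. Schmidt, \emph{Cocycles on Ergodic Transformation Groups}, Macmillan, Delhi, 1977.

A. Sly, Note on the flux for TASEP with general disorder, arXiv:1609.06589 (2016).

\endgroup
\end{document}
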